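# Online bipartite matching needs $n\log^{2-o(1)}n$ recourse

Claude

*Autonomous unpublished manuscript*

**Abstract.** Clients arrive online in a bipartite graph, and an algorithm must maintain a maximum matching with few reassignments. The best known bounds on the total recourse were $\Omega(n\log n)$, from 1995, and $O(n\log^2 n)$. The lower bound was conjectured to be tight, even for the shortest augmenting path algorithm. We disprove this conjecture. Every deterministic algorithm needs $\Omega(n(\log n/\log\log n)^2)$ recourse, even on graphs of maximum degree three. The shortest augmenting path algorithm needs $\Omega(n\log^2 n/\log\log n)$. Hence the known upper bounds for online matching and online matroid intersection are optimal for deterministic algorithms up to $\log\log n$ factors. In contrast, on bounded-degree graphs a fractional matching can be maintained with recourse $O(n\log^{3/2}n)$.

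## 1. Introduction

A set of *servers* is given, and $n$ *clients* arrive one at a time, each with its edges to the servers. After every arrival the algorithm must hold a maximum matching. Its *recourse* is the total number of times a client is assigned or reassigned. In all instances below every client can be matched, so the recourse is within a factor two of the number of edge changes. The *shortest augmenting path* algorithm (SAP) augments along a shortest augmenting path from each new client. We write $\log$ for $\log_2$.

### Previous results

Grove, Kao, Krishnan and Vitter [1] introduced the problem. They proved an $\Omega(n\log n)$ lower bound, and a matching upper bound for clients of degree two. Chaudhuri, Daskalakis, Kleinberg and Lin [2] proved that SAP has recourse $O(n\log n)$ for a random arrival order, and conjectured the same bound for every order. The conjecture holds on forests [5].

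For general graphs, Bosek, Leniowski, Sankowski and Zych [3] obtained $O(n^{3/2})$. Bernstein, Holm and Rotenberg [4] then proved that SAP has recourse $O(n\log^2 n)$. Buchbinder, Gupta, Hathcock, Karlin and Sarkar [6] extended this bound to the intersection of an arbitrary matroid with a partition matroid whose parts arrive online. They asked whether the bound can be improved to $O(n\log n)$, or the lower bound raised, even for matchings. They also asked whether the fractional problem admits a better bound.

Recently Baligács, Bosek, Putra, Sokołowski and Zych-Pawlewicz [7] proved an $\Omega(n\log^2 n)$ bound in the *malicious* model, where the adversary may replace the algorithm's matching for free before each arrival. That result does not apply to the standard model, for which they record the gap between $n\log n$ and $n\log^2 n$ as open.

### New results

All our results are in the standard model.

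**Theorem 1.** *For every deterministic online algorithm and every large $n$, there is an instance with $n$ servers, $n$ clients and a perfect matching on which the recourse is at least*
$$\Big(\frac1{64}-o(1)\Big)\,n\Big(\frac{\log n}{\log\log n}\Big)^2 .$$
*The same bound, with a smaller constant, holds on graphs of maximum degree three.*

The algorithm may change its matching arbitrarily at every step. The adversary only inspects the current matching, so the bound also holds for randomized algorithms against an adaptive adversary. By [1], degree three cannot be replaced by degree two.

**Theorem 2.** *With any deterministic online tie-breaking rule, SAP has worst-case recourse $\Omega(n\log^2 n/\log\log n)$.*

Bipartite matching is the intersection of two partition matroids. Together with [4] and [6], Theorem 1 therefore gives the following.

**Corollary.** *The optimal deterministic recourse is $n(\log n)^{2-o(1)}$, both for online bipartite matching and for online matroid intersection maintenance at rank $n$.*

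A *fractional* algorithm maintains weights $y_{cs}\ge0$ on the edges. They must sum to exactly $1$ at each client and to at most $1$ at each server. Its recourse is $\sum_t\|y^t-y^{t-1}\|_1$.

**Theorem 3.** *Let $n\ge D\ge2$. There is a deterministic online fractional algorithm with recourse $O(n\log^{3/2}n\,\sqrt{\log D})$ on every matchable sequence of $n$ clients of degree at most $D$.*

This answers the fractional question of [6] for matchings with $D=n^{o(1)}$. It also shows that integrality is essential to Theorem 1 on graphs of degree three. We make no claim about the running time of this algorithm.

## 2. Segments

Both lower bounds use paths of degree-two clients, the gadget behind the bound of [1].

A *segment* of length $\ell$ consists of servers $s_1,\dots,s_\ell$ and $\ell-1$ clients called *links*. Link $i$ is adjacent to exactly $s_i$ and $s_{i+1}$. The servers $s_1$ and $s_\ell$ are the left and right *ends*. Other clients may also be adjacent to the servers of a segment. We *join* two disjoint segments by inserting a link between an end of each.

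**Lemma 4.** *In a matching that covers the links of a segment, exactly one server $s_g$ of the segment is not matched to one of these links. Link $i$ is matched to $s_i$ if $i<g$, and to $s_{i+1}$ if $i\ge g$.*

*Proof.* The links use $\ell-1$ of the $\ell$ servers. If $s_g$ is the remaining one, then link $g-1$ must use $s_{g-1}$, so link $g-2$ must use $s_{g-2}$, and so on. The other side is symmetric. ∎

We call $s_g$ the *gap*. At most one outside client is matched into a segment, and it sits at the gap. Moving the gap from $s_g$ to $s_{g'}$ reassigns at least $|g-g'|$ links.

## 3. The lower bound for all algorithms

The adversary inserts a few clients, called *probes*, adjacent to the left ends of many segments. It looks at which segments they occupy and attacks just those from the right, with a smaller group of probes. It continues recursively, alternating sides. Each round of attacks drives the probes onto new segments, so a few probes visit almost all the segments.

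At the bottom of the recursion the segments are joined into longer ones. Almost all the servers are then available to play the whole game again.

### 3.1 The construction

Fix $d\ge3$ and put $K=4d^2$. The following procedure takes a *pool* $A$ of $K^j$ disjoint segments of equal length.

> **Sweep$(A,j)$**
>
> If $j=1$, join the $K$ segments from left to right into one segment, called an *output*.
>
> If $j\ge2$:
>
> 1. Insert $2K^{j-1}$ probes. If $j$ is even, each probe is adjacent to the left ends of all segments of $A$. If $j$ is odd, it is adjacent to their right ends.
> 2. Repeat $K-2$ times: choose a set $B$ of $K^{j-1}$ segments of $A$ that this call has not chosen before, each currently occupied by a probe of this call. Run Sweep$(B,j-1)$.

The adversary first inserts links to form at least $K^{2d}$ disjoint segments of length $\ell_0\ge2$. Let $n_0\ge \ell_0K^{2d}$ be the total number of servers in them.

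It then runs phases $i=0,\dots,d-1$. The segments available in phase $i$ have length $\ell_0K^i$. The adversary divides them into pools of size $K^d$, ignoring fewer than $K^d$ leftovers, and runs Sweep$(\cdot,d)$ on each pool. The outputs are the segments available in phase $i+1$.

### 3.2 Analysis

**Lemma 5.** *At every moment, some matching covers all clients inserted so far.*

*Proof.* Every call with $j\ge2$, finished or not, has at least $K^j-(K-2)K^{j-1}=2K^{j-1}$ segments that it has not chosen. Assign its probes to distinct such segments.

A segment that a call has not chosen was chosen by every ancestor of that call, and has not been passed to any descendant. In particular, it has not been joined into a longer segment. So the unchosen segments of all calls, over all phases, are pairwise disjoint maximal segments.

Thus each maximal segment is assigned at most one probe. Put its gap at the server that this probe needs, and match its links as in Lemma 4. ∎

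The algorithm must therefore keep every client matched.

**Lemma 6.** *The choice in step 2 is always possible.*

*Proof.* A finished call Sweep$(B,j)$, together with its descendants, has inserted exactly $K^j-(K-2)^{j-1}$ clients. This holds for $j=1$, and the inductive step is
$$2K^{j-1}+(K-2)\big(K^{j-1}-(K-2)^{j-2}\big)=K^j-(K-2)^{j-1}.$$
These clients, and the original links of $B$, have all their neighbours among the servers of $B$. The pool $B$ has $K^j$ more servers than original links. So at most $(K-2)^{j-1}$ other clients can be matched to servers of $B$.

Now consider a call Sweep$(A,j)$ that is about to choose. It has fewer than $K$ finished subcalls. Their pools together hold at most $K(K-2)^{j-2}\le K^{j-1}$ of its $2K^{j-1}$ probes. At least $K^{j-1}$ probes are therefore matched into segments not yet chosen. By Lemma 4, these segments are distinct. ∎

Let $n_{i+1}$ be the number of servers in the outputs of phase $i$.

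**Lemma 7.** *We have $n_i\ge n_0/2$ for $0\le i\le d$.*

*Proof.* The leftovers of phase $i\le d-1$ contain at most $K^d\ell_0K^i\le n_0/K$ servers. Each pool yields $(K-2)^{d-1}$ outputs. These contain a fraction $(1-2/K)^{d-1}\ge1-2(d-1)/K$ of the pool's servers. Hence
$$n_{i+1}\ge n_i-\frac{2d}{K}\,n_0=n_i-\frac{n_0}{2d}. \qquad ∎$$

**Proof of Theorem 1 without the degree bound.** Consider a segment, of length $\ell$, that becomes part of an output in phase $i$. It was chosen successively by calls with $j=d,d-1,\dots,2$. At these $d-1$ moments its gap was alternately at its two ends. So its links were reassigned at least $(d-2)(\ell-1)\ge(d-2)\ell/2$ times during the phase.

Segments of one phase have disjoint sets of links, and the phases are disjoint in time. The total recourse is therefore at least
$$\sum_{i=0}^{d-1}\frac{(d-2)\,n_{i+1}}2\ \ge\ \frac{d(d-2)}4\,n_0 .$$

Given $n$ servers, take $\ell_0=2$ and $n_0=2\lfloor n/2\rfloor$. Let $d$ be the largest integer with $2(4d^2)^{2d}\le n$. Then $d=(\frac14+o(1))\log n/\log\log n$, which gives the stated bound.

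Finally, add a degree-one client at each server missed by the matching of Lemma 5. The instance now has $n$ clients and a perfect matching. ∎

### 3.3 Maximum degree three

Take $\ell_0=3dK^d$ and make two changes.

*Separate attachment points.* Whenever a probe would be attached to the left end of a segment, attach it instead to one of the first $\ell_0/3$ servers of that segment to which no probe has been attached. Treat right ends symmetrically. In one phase a segment is adjacent to at most $\sum_{j=2}^d2K^{j-1}\le K^d$ probes. There are $d$ phases and $\ell_0/3=dK^d$, so such a server always exists.

*Split probes.* Replace a probe with neighbours $v_1,\dots,v_r$ by clients $c_1,\dots,c_r$ and private servers $g_1,\dots,g_{r-1}$. Client $c_a$ is adjacent to $v_a$, and to $g_{a-1}$ and $g_a$ when these exist. A matching that covers these clients matches at least one $c_a$ to $v_a$. Conversely, for each $a$, they can be covered using only $v_a$ and the private servers.

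All degrees are now at most three. Lemma 5 still holds, by the converse property. A split probe adds exactly one more client than servers, and it occupies at least one server of its pool. So the counting in Lemma 6 is unchanged, as is Lemma 7.

Between consecutive choices, the gap of a segment of length $\ell$ moves at least $\ell-2\ell_0/3\ge\ell/3$ positions. The recourse is thus at least $d(d-2)n_0/6$.

There are no more private servers than attachment points, so at most $2n_0$ servers are used. Let $d$ be largest with $2\ell_0K^{2d}\le n$, and let $n_0$ be the largest multiple of $\ell_0$ not exceeding $n/2$. Then $n_0\ge n/4$ and $d=\Theta(\log n/\log\log n)$.

To obtain a perfect matching, add a degree-one client at each unused server, and at an end of each maximal segment that has no probe assigned in Lemma 5. The degrees remain at most three. This completes the proof of Theorem 1. ∎

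## 4. A stronger bound for shortest augmenting paths

In Section 3 the segments grow by a factor $K$ in each phase, which costs one factor of $\log\log n$. Against SAP, we can arrange that they grow by only a constant factor per phase on average.

### 4.1 Heights

Given the current matching, draw an arc $s\to s'$ between distinct servers if the client matched to $s$ is adjacent to $s'$. The *height* $h(s)$ is the number of servers on a shortest directed path from $s$ to a free server, or $\infty$ if there is none. Free servers have height $1$.

In an SAP step, the new client and every displaced client move to a neighbour of minimum height. The recourse of the step is the number of servers on the path.

We use the following standard fact about shortest augmenting paths (compare [4, 8]).

**Lemma 8.** *Under SAP, heights never decrease.*

*Proof.* Let $h$ denote the heights before a step. Every old arc $s\to s'$ satisfies $h(s)\le h(s')+1$. Every new arc does too, since each client that moves goes to a neighbour minimizing $h$. Every server that is free after the step has $h=1$. Hence $h$ is a lower bound on the new heights. ∎

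### 4.2 Suppliers

An *$(\ell,h,w)$-supplier* is a subroutine of the adversary. On each request it may insert some clients, and it then *offers* a batch of $w$ disjoint segments of length $\ell$. Each offered segment has its gap at one end, the *bottom*. The other end is the *top*.

A segment is *taken*, and is no longer on offer, when an augmenting path enters its top. Since links have degree two, this path runs through the whole segment and moves the gap to the top. A request is allowed only when nothing is on offer.

The supplier's *territory* consists of the servers put into use by it or its subroutines, except those in segments that have been taken from it. Assume that augmenting paths of clients inserted by others enter the territory only at tops on offer. Under this assumption the supplier must guarantee:

* **(S1)** Every top on offer has height exactly $h$.
* **(S2)** Every client inserted by the supplier has an augmenting path, and the path chosen by SAP stays in the territory. A path that takes a segment stays in the territory from then on, and meets no other segment on offer.

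Fix an integer $K\ge2$. We use three elementary constructions. Distinct input suppliers use disjoint sets of servers.

**Fresh.** *There is an $(\ell,\ell,w)$-supplier for all $\ell,w\ge1$.*

If $\ell=1$, offer unused servers. Otherwise build each segment as follows. Insert a link between two unused servers. Call the server it takes $s_2$ and the other $s_1$. For $i=2,\dots,\ell-1$, insert a link between $s_i$ and an unused server $s_{i+1}$. SAP matches this link to $s_{i+1}$. The bottom $s_1$ stays free, so (S1) and (S2) hold.

**Flip.** *From an $(\ell,h,Kw)$-supplier we obtain an $(\ell,h+\ell,w)$-supplier.*

Request a batch $A$ from the input. Insert $w$ probes, each adjacent to all the tops of $A$. Call these tops the *ports*.

The port of an untaken segment has height $h$, and by Lemma 8 no port ever has smaller height. Once a probe occupies a port, that port has height at least $h+1$, since all its outgoing arcs lead to ports. By Lemma 8 this bound persists forever. Thus, as long as $A$ has an untaken segment, a new or displaced probe takes an untaken segment.

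In particular, the new probes take $w$ segments. Offer these segments upside down, with the occupied ports as bottoms. When one of them is taken, its probe is displaced and takes another segment of $A$. Once the whole batch has been taken, the probes occupy $w$ new segments, which form the next batch.

Offer $K-1$ batches in this way. After that, all of $A$ has been taken from the input. *Discard* the last $w$ segments, leaving the probes on them. On the next request, start again with a new input batch and new probes.

While any segment is on offer, $A$ still has an untaken segment. So every bottom on offer has height $h+1$, and every top on offer has height $h+\ell$. This proves (S1).

A path that starts at a probe or takes an offered segment enters the input's territory at an untaken port. Hence the input's assumption holds, and the path stays in the input's territory. This proves (S2).

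**Double.** *Given a main $(\ell,h,w)$-supplier and a side $(\ell',h',1)$-supplier, with $\ell'\mid\ell$ and $h'<h$, we obtain a $(2\ell,h+\ell,w)$-supplier.*

Request a main batch, and extend each of its segments $\ell/\ell'$ times as follows. Request a side segment $\tau$, and insert a link between the top of $\tau$ and the current top of the segment being extended. The latter has height at least $h>h'$, so SAP takes $\tau$. The joined segment still has its gap at the original bottom. Its new top is the former bottom of $\tau$, and its length and top height have both increased by $\ell'$.

Offer the extended batch. Each top has height $h+\ell$, which proves (S1). The augmenting paths of the new links stay in the side territory. A path that takes an extended segment follows the links down to the top of its main segment, and takes that segment. So the assumptions of both inputs hold, and (S2) follows.

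In all three constructions the height parameter is at least the length.

### 4.3 The recursion

Fix an integer $L\ge1$ and put $t_j=\lfloor L/2^j\rfloor$, so that $\sum_jt_j\le2L$. We define suppliers $F_k$ with length $4^k$, batch size $1$, and height less than $4^{k+1}L$.

Let $F_0$ be the Fresh $(1,1,1)$-supplier. For $k\ge1$, start with a Fresh supplier of length $4^k/2^{k-1}$ and batch size $K^{t_0+\dots+t_{k-1}}$. Then perform stages $j=k-1,\dots,0$. Stage $j$ starts with length $4^k/2^j$ and has two steps:

1. Apply Flip $t_j$ times.
2. If $j\ge1$, apply Double, with a new copy of $F_{k-j-1}$ as the side supplier.

Step 2 is legal. The side length $4^{k-j-1}$ divides $4^k/2^j$. The main height is at least $(1+t_j)4^k/2^j>4^{k-j}L$, which exceeds the height of $F_{k-j-1}$.

The final height is
$$4^k+\sum_{j<k}t_j\frac{4^k}{2^j}\le4^k\Big(1+\frac{4L}3\Big)<4^{k+1}L,$$
as required.

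**Recourse.** The *score* of a server is the number of Flip suppliers it has passed through. Each of them took the server by a different augmenting path, so the total recourse is at least the sum of the scores.

Let $f_k$ be the average score in a segment offered by $F_k$. For $1\le j<k$, a fraction $2^{-j}$ of this segment comes from $F_{k-j-1}$. The whole segment passes through the $L$ Flips of stage $0$. Thus $f_0=0$, and for $k\ge1$,
$$f_k\ge L+\sum_{j=1}^{k-1}2^{-j}f_{k-j-1}.$$
We have $\sum_{j=1}^{k-1}2^{-j}(k-j-1)\ge\sum_{j\ge1}2^{-j}(k-j-1)=k-3$. Induction therefore gives
$$f_k\ge Lk/3 .$$

**Proof of Theorem 2.** Set
$$q=\Big\lfloor\frac{\log n}6\Big\rfloor,\qquad L=\Big\lfloor\frac{\log n}{20\log\log n}\Big\rfloor,\qquad K=8Lq,\qquad m=\Big\lfloor\frac n{2\cdot4^q}\Big\rfloor .$$
Request $m$ segments from $F_q$. Take each one by inserting a client adjacent only to its top. Every client gets matched, and the recourse is at least
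$$m\,4^q\,Lq/3=\Omega(n\log^2n/\log\log n).$$

It remains to show that the number $n'$ of servers used is at most $n$. Apart from the $m$ delivered segments, every segment in an earlier batch of an elementary supplier has been discarded or has become part of a segment offered by the next supplier. So at the end, each server used is of one of three kinds.

* *It is in a delivered segment.* There are at most $n/2$ such servers.
* *It was discarded.* Each Flip discards at most a $1/K$ fraction of the servers it takes, and each server is taken by at most $2Lq$ Flips. So there are at most $2Lqn'/K=n'/4$ such servers.
* *It is in the latest batch of an elementary supplier.* By induction, $F_q$ contains at most $2^q$ copies of suppliers $F_k$. Each copy contributes at most $2L+q$ elementary suppliers of its own, and a batch has at most $K^{2L}4^q$ servers. Since $8^q\le\sqrt n$ and $K^{2L}\le(\log n)^{4L}\le n^{1/5}$, there are $o(n)$ such servers.

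Hence $n'\le n/2+n'/4+o(n)$, so $n'\le n$ for large $n$. Adding degree-one clients at the free servers brings the number of clients to exactly $n$. ∎

## 5. Fractional matchings

We now prove Theorem 3. We reduce to a known input distribution, a standard device in online learning, and steer the solution towards the conditional expectation of an assignment chosen in hindsight. The levels and the ball-growing argument adapt the balanced loads and the expansion lemma of [4].

### 5.1 Two reductions

For a fixed finite server set there are finitely many admissible input sequences. A fractional algorithm chooses a point of a polytope for each prefix. So the algorithms form a compact convex set, on which the recourse for each input is convex and continuous. By the minimax theorem [10], the best worst-case recourse equals the maximum, over input distributions, of the best expected recourse. It therefore suffices to bound the expected recourse for an arbitrary *known* distribution.

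Let $J=\lceil\log n\rceil$ and $N=2^J$. Replace each client by $N$ *copies* of unit demand, arriving one at a time, and give each server capacity $N$. Averaging over the copies of each client gives a solution to the original problem with at most $1/N$ times the recourse. From now on, time counts arrivals of copies.

### 5.2 Levels and targets

Put $b_j=(1-2^{-j})N$ for $0\le j\le J$, and $b_{J+1}=N$. A *$j$-assignment* maps some of the copies to adjacent servers, with at most $b_j$ copies per server. Let $X_j(t)$ be the set of copies missed by some maximum $j$-assignment of the first $t$ copies. The Dulmage–Mendelsohn decomposition [9] gives the following.

> $(*)$ Every maximum $j$-assignment of the first $t$ copies assigns each of them outside $X_j(t)$ to a server with no neighbour in $X_j(t)$.

We have $X_j(t)\subseteq X_j(t+1)$, because a maximum assignment stays maximum if we augment from the new copy when possible.

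We also have $X_{j+1}(t)\subseteq X_j(t)$. Indeed, by $(*)$, any $(j+1)$-assignment of copies in $X_j(t)$ can be extended to all the copies outside $X_j(t)$. So a maximum one misses none of the latter.

Finally, $X_0(t)$ contains every copy present, and $X_{J+1}(t)$ is empty.

The *level* of a copy $c$ at time $t$ is the $j\in\{1,\dots,J+1\}$ with $c\in X_{j-1}(t)\setminus X_j(t)$. It never decreases over time. The level of a server is the largest level of an adjacent copy.

A copy whose level on arrival exceeds $j$ does not increase the size of a maximum $j$-assignment. That size is eventually at least $b_jn$, since the original clients are matchable. Hence, for $0\le j\le J$,
$$\text{at most }2^{-j}Nn\text{ copies have level greater than }j\text{ on arrival.}\tag{1}$$

Let $Z_j$ be the final $j$-assignment obtained by processing the whole input in order and augmenting from each new copy when possible. Its restriction to any prefix is maximum for that prefix. By $(*)$, if $c$ has level $j$ at time $t$, then $Z_j(c)$ is defined and also has level $j$ at time $t$. For such a copy, define the *target*
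$$z_{cs}=\Pr[\,Z_j(c)=s\mid\text{the input up to time }t\,].$$
Levels are determined by the input so far. Therefore:

* $\sum_sz_{cs}=1$ for each copy $c$;
* $z_{cs}>0$ only if $c$ and $s$ are adjacent and have the same level;
* $\sum_cz_{cs}\le b_j$ for each server $s$ of level $j$.

### 5.3 Paths that move towards the target

Fix $0<\eta\le1$. Suppose that $y$ respects the capacities, assigns all old copies fully, and assigns an amount $a<1$ of the new copy $c_0$.

An augmenting path goes from $c_0$ to an unsaturated server. It increases $y_{cs}$ along arcs $c\to s$, and decreases a positive $y_{cs}$ along arcs $s\to c$. Call an arc $c\to s$ *good* if $y_{cs}<(1-\eta)z_{cs}$. Call an arc $s\to c$ *good* if $y_{cs}>(1+\eta)z_{cs}$. All other arcs are *bad*.

**Lemma 9.** *If $c_0$ has level $j\le J$, there is a simple augmenting path with $O((1+\eta2^j)\log n)$ bad arcs. If it has level $J+1$, there is one with at most $2n+1$ arcs.*

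*Proof.* An augmenting path exists by feasibility. On a shortest one, every server but the last is saturated, and at most $n$ servers are saturated. This proves the second claim.

For the first claim, use the arcs $c\to s$ with $z_{cs}>0$ and the arcs $s\to c$ with $y_{cs}>0$. Levels do not increase along these arcs. Let $B_r$ be the set of vertices reachable from $c_0$ with at most $r$ bad arcs. Say it contains $\sigma_r$ servers and $\gamma_r$ copies, and put $V_r=N\sigma_r+\gamma_r$.

Suppose all servers in $B_r$ are saturated. Each has level at most $j$, so its $y$-load exceeds its $z$-load by at least $2^{-j}N$. Also, each copy has at least as much $z$-mass as $y$-mass. Sum these inequalities over $B_r$ and cancel the edges inside $B_r$. This gives
$$2^{-j}N\sigma_r\le\sum_{s\in B_r,\ c\notin B_r}(y_{cs}-z_{cs})+\sum_{c\in B_r,\ s\notin B_r}(z_{cs}-y_{cs}).$$

A positive term corresponds to an arc leaving $B_r$. Such an arc is bad, so the term is at most $\eta z_{cs}$, and the arc ends in $B_{r+1}\setminus B_r$. The $z$-mass at a copy is $1$, and at a server it is at most $N$. Therefore
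$$2^{-j}N\sigma_r\le\eta\,(V_{r+1}-V_r).$$

The copies in $B_r$ place all their $z$-mass on servers in $B_{r+1}$, so $\gamma_r\le N\sigma_{r+1}$. It follows that
$$V_r\le2N\sigma_r+(V_{r+1}-V_r)\le(1+\eta2^{j+1})(V_{r+1}-V_r).$$

Thus $V_r$ grows by a factor of at least $1+1/(1+\eta2^{j+1})$ as long as all servers in $B_r$ are saturated. During this time $1\le V_r\le2Nn\le4n^2$. So $B_r$ contains an unsaturated server for some $r=O((1+\eta2^j)\log n)$. ∎

### 5.4 The algorithm

For scalars $y,z\in[0,1]$, put
$$R=\sqrt{(y-z)^2+\eta^2z^2},\qquad \psi(y,z)=2R+\frac4\eta\,z\ln\frac1z,$$
with $0\ln(1/0)=0$. The potential is $\Psi(y,z)=\sum_{c,s}\psi(y_{cs},z_{cs})$. It has three properties.

**(a)** The function $\psi$ is convex and $2$-Lipschitz in $y$. If $|y-z|>\eta z$, moving $y$ towards $z$ decreases $\psi$ at rate at least $\sqrt2$.

**(b)** The function $\psi$ is concave in $z$. Indeed, $R\ge\eta z$, and Cauchy–Schwarz gives $\eta^2y^2\le(1+\eta^2)R^2\le2R^2$. So for $z>0$,
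$$\frac{\partial^2\psi}{\partial z^2}=\frac{2\eta^2y^2}{R^3}-\frac4{\eta z}\le0 .$$

**(c)** Each copy contributes between $0$ and $6+(4/\eta)\ln D$ to $\Psi$. This follows from $R\le|y-z|+\eta z$ and the entropy bound $\ln D$.

When a copy arrives, the algorithm updates $z$. It then moves from its current solution $y^-$ to a feasible solution $y$ minimizing
$$\|y-y^-\|_1+\Psi(y,z).$$

**Proof of Theorem 3.** Let $G(a)$ be the minimum of this expression when the new copy is assigned an amount $a\in[0,1]$. The function $G$ is convex, and lower semicontinuous by compactness, so it is continuous on $[0,1]$. Also $G(0)\le\Psi(y^-,z)$.

Let $\rho_t$ be the bound of Lemma 9 for the copy arriving at time $t$. For $a<1$, take a minimizer for $G(a)$ and push a small amount along the path from that lemma. By (a), a good arc changes the objective at rate at most $1-\sqrt2<0$, and a bad arc at rate at most $3$. So the right derivative of $G$ is at most $3\rho_t$ throughout $[0,1)$. The algorithm's new solution therefore satisfies
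$$\|y-y^-\|_1+\Psi(y,z)\le\Psi(y^-,z)+3\rho_t.\tag{2}$$

We account for the update of $z$ in two steps. First condition on the new information, keeping the old levels. This is a martingale step with $y^-$ fixed. By (b) and Jensen's inequality, it does not increase $\Psi$ in expectation.

Then change the levels and add the new copy. Each copy is affected by this second step at most $J+1$ times in total. By (c), each occasion raises $\Psi$ by $O(\eta^{-1}\log D)$.

The potential starts at zero and is nonnegative. Summing (2) over time, the expected recourse on the copies is at most
$$O(Nn\,\eta^{-1}\log n\log D)+3\,\mathbb E\sum_t\rho_t .$$
By (1) and Lemma 9,
$$\sum_t\rho_t\le\sum_{j=1}^J2^{1-j}Nn\cdot O\big((1+\eta2^j)\log n\big)+n(2n+1)=O\big(Nn(\log n+\eta\log^2n)\big).$$
Divide by $N$ and take $\eta=\sqrt{\log D/\log n}$. The expected recourse is $O(n\log^{3/2}n\sqrt{\log D})$ for every input distribution, and the minimax reduction completes the proof. ∎

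## 6. What remains open

A factor of $(\log\log n)^2$ still separates the bounds for deterministic algorithms, and a factor of $\log\log n$ separates those for SAP. Our lower bounds do not apply to randomized algorithms against an oblivious adversary, for which $O(n\log n)$ remains possible. Theorem 3 gives no improvement when degrees are polynomial in $n$, and it does not treat general matroids.

## References

1. E. Grove, M.-Y. Kao, P. Krishnan, J. S. Vitter. Online perfect matching and mobile computing. WADS 1995.
2. K. Chaudhuri, C. Daskalakis, R. Kleinberg, H. Lin. Online bipartite perfect matching with augmentations. INFOCOM 2009.
3. B. Bosek, D. Leniowski, P. Sankowski, A. Zych. Online bipartite matching in offline time. FOCS 2014.
4. A. Bernstein, J. Holm, E. Rotenberg. Online bipartite matching with amortized $O(\log^2 n)$ replacements. SODA 2018; J. ACM, 2019. arXiv:1707.06063.
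5. B. Bosek, D. Leniowski, P. Sankowski, A. Zych-Pawlewicz. A tight bound for shortest augmenting paths on trees. arXiv:1704.02093.
6. N. Buchbinder, A. Gupta, D. Hathcock, A. R. Karlin, S. Sarkar. Maintaining matroid intersections online. SODA 2024. arXiv:2309.10214.
7. J. Baligács, B. Bosek, P. Putra, M. Sokołowski, A. Zych-Pawlewicz. A tight lower bound for malicious online bipartite matching with limited recourse budget. arXiv:2608.22524, 2026.
8. A. Gupta, A. Kumar, C. Stein. Maintaining assignments online: matching, scheduling, and flows. SODA 2014.
9. A. L. Dulmage, N. S. Mendelsohn. Coverings of bipartite graphs. Canad. J. Math. 10, 1958.
10. M. Sion. On general minimax theorems. Pacific J. Math. 8, 1958.
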